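\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\lk}{lk}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title{Local Spectral Expanders without Topological Overlap via Heavy Tails}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A $d$-dimensional simplicial complex has topological overlap if every continuous map to $\RR^d$ sends a constant fraction of its top faces over a single point. The standard spectral notion of expansion for complexes is Garland's condition: every link of codimension two has second eigenvalue at most some $\lambda<1/d$. It gives spectral gaps for all Laplacians and kills real cohomology below the top degree, but it has not been known whether it gives topological overlap.

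We show that it does not, in every dimension $d\ge27$. The main ingredient is a complex of finite volume, weighted by a multivariate Student distribution, that satisfies Garland's condition and still carries a nontrivial integer cocycle. We cap off this complex, use it to hollow out every top face of a bounded-degree expander, and convert the result into an unweighted simplicial complex.
\end{abstract}

\section{Introduction}

B\'ar\'any \cite{Bar82} proved that for any finite set in $\RR^d$, some point lies in a constant fraction of the simplices spanned by the set. Gromov \cite{Gro10} showed that this remains true when the simplices are drawn by an arbitrary continuous map, and proposed the property as a definition of expansion in high dimensions. A pure $d$-dimensional complex $X$ has \emph{topological overlap} $c$ if for every continuous $f:X\to\RR^d$, some point lies in the images of at least a $c$ fraction of the $d$-faces. For graphs this follows from a spectral gap, by cutting the line at the median image of a vertex.

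The spectral theory in higher dimensions goes back to Garland \cite{Gar73}. Say that $X$ satisfies \emph{Garland's condition} with parameter $\lambda<1/d$ if all its links of dimension at least one, including $X$ itself, are connected, and the random walk on each one-dimensional link has second eigenvalue at most $\lambda$. Oppenheim \cite{Opp18} named this property \emph{local spectral expansion}. It implies that all Laplacians of $X$ below the top degree have spectral gaps depending only on $d$ and $\lambda$, and hence that $\widetilde H^k(X;\RR)=0$ for $k<d$. For $d=2$ it is the well-known criterion for property (T) \cite{BS97,Zuk03}.

Sufficiently strong spectral hypotheses give overlap for \emph{affine} maps \cite{FGLNP12,PRT16,Opp20}. The results for continuous maps go through coboundary or cosystolic expansion instead \cite{Gro10,DKW18,KKL16,EK16,DD23}. Gundert and Wagner \cite{GW16} showed that spectral expansion does not imply coboundary expansion over $\mathbb F_2$. This closes one route to topological overlap, but does not supply a map with small overlap. On the positive side, Bader and Sauer \cite{BS24} showed that property (T) upgrades from $\ell^2$ to $\ell^1$ expansion in degree one, and deduced waist inequalities in codimension two. The surveys \cite{Lub14,Lub18} discuss the gap between the spectral and topological theories. To our knowledge, two basic questions have remained open.
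\begin{enumerate}
\item Does Garland's condition imply topological overlap?
\item For an infinite complex of finite volume, does Garland's vanishing theorem extend from square-summable cocycles to, say, summable ones?
\end{enumerate}

We answer both in the negative. Our main result concerns ordinary, unweighted complexes.

\begin{thm}[No topological overlap]\label{thm:main}
For every $d\ge27$ there is $\lambda<1/d$ with the following property. For every $c>0$ there are a finite pure $d$-dimensional simplicial complex $X$ satisfying Garland's condition with parameter $\lambda$, and a continuous map $f:X\to\RR^d$, such that every point of $\RR^d$ lies in the images of less than a $c$ fraction of the $d$-faces.
\end{thm}

It is essential here that $\lambda$ does not depend on $c$. The theorem rests on our answer to the second question, whose terminology is explained in Section~\ref{sec:delta}.

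\begin{thm}[No vanishing below $\ell^2$]\label{thm:cusp}
There is a countable $26$-dimensional $\Delta$-complex $G$, with balanced weights of finite total mass, that satisfies Garland's condition and carries an integer $25$-cocycle $\alpha$ that is nonzero in $H^{25}(G;\RR)$. Moreover $\sum_\rho w(\rho)|\alpha(\rho)|^p<\infty$ for all $0<p\le1.99$.
\end{thm}

The two theorems are linked as follows. A cocycle that is not square-summable can be destroyed, with a uniform spectral gap, by adding faces of arbitrarily small total weight far out in its tail. The Laplacian notices these faces because the cocycle is huge there. Overlap only counts faces, and ignores them.

\begin{rem}[Range of parameters]
Our $\lambda$ is only slightly below $1/d$, and our complexes do not have bounded degree. The construction says nothing about $d\le26$, or about the stronger hypothesis that $\lambda$ is much smaller than $1/d$.
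\end{rem}

\section{Local spectral expansion and certificates}

Garland's condition is hard to preserve when complexes are cut and glued. In this section we introduce a looser condition that is easy to preserve, and state the three results about it from which Theorem~\ref{thm:main} follows.

\subsection{Weighted $\Delta$-complexes}\label{sec:delta}

We work with $\Delta$-complexes (semi-simplicial sets). Each cell $\rho$ has an ordered list of $|\rho|=\dim\rho+1$ \emph{positions}, and deleting a position $i$ gives a face $\rho\setminus i$. We call $|\rho|$ the \emph{size} of $\rho$. Different positions may be the same vertex, and different cells may have the same faces. There is one empty cell. In a $d$-dimensional complex, cells of size $d$ are \emph{ridges}. Cells carry weights $w>0$, and the weight of a set of cells is the sum over its nonempty members.

The link $\lk\tau$ is the following weighted graph. Its vertices, which we call \emph{states}, are the pairs $x=(\rho,i)$ with $\rho\setminus i=\tau$, and we put $w(x)=w(\rho)$. Each cell $\sigma$ with two positions $i,j$ whose deletion leaves $\tau$ gives an edge of weight $w(\sigma)$, joining the states given by $\sigma\setminus j$ and $\sigma\setminus i$. Loops count twice at their state. For a function $f$ on the states, let
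$$M_\tau(f)=\sum_xw(x)f(x),\qquad \|f\|^2=\sum_xw(x)f(x)^2,\qquad A_\tau(f)=2\sum_{e=xy}w(e)f(x)f(y).$$
Put $\deg\tau=M_\tau(1)/w(\tau)$. The edges at $x=(\rho,i)$ correspond to the states of $\lk\rho$, so their total weight is $w(x)\deg\rho$.

The weights are \emph{balanced} if $\deg\tau=1$ for all cells below the top dimension. Any weights on the top cells of a pure complex extend uniquely to balanced weights, provided the sums converge. The \emph{second eigenvalue} of a link is then the top of the spectrum of its random walk on functions of mean zero, and Garland's condition is defined as before. A second eigenvalue of at most $\lambda\in[0,1)$ means that
\begin{equation}\label{eq:link}
A_\tau(f)\le\lambda\|f\|^2+(1-\lambda)M_\tau(f)^2/w(\tau).
\end{equation}

\subsection{Certificates}

Garland's proof shares the degree of each cell equally among the links in which the cell is a state. We allow unequal shares, including negative ones. An \emph{allocation} assigns a real number $b(x)=b(\rho,i)$ to each state. Given one, define
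$$D_\tau(f)=\sum_xw(x)b(x)f(x)^2-A_\tau(f),\qquad Q_\tau(f)=\frac{M_\tau(f)^2}{w(\tau)}+D_\tau(f),\qquad s(\rho)=\deg\rho-\sum_ib(\rho,i).$$
We call $s(\rho)$ the \emph{surplus} of $\rho$.

\begin{dfn}[Certified complexes]\label{dfn:cert}
An \emph{$\eps$-certified $d$-complex} is a finite connected weighted $\Delta$-complex of dimension at most $d$, with an allocation on the cells of sizes $2,\dots,d$, such that
\begin{itemize}
\item $Q_\tau\succeq0$ whenever $1\le|\tau|\le d-1$,
\item $s(\rho)\ge\eps$ whenever $2\le|\rho|\le d$, and
\item all allocations, and the degrees of all nonempty cells, are at most $1/\eps$ in absolute value.
\end{itemize}
\end{dfn}

The weights need not be balanced, and the complex need not be pure. Unequal sharing is in the spirit of the angle criteria of \cite{DJ02}, and the forms $Q_\tau$ resemble the Hessians of the hereditary Lorentzian polynomials of \cite{BL23}.

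\begin{exa}\label{exa:balanced}
Suppose the weights are balanced and the links of cells of size $j-1$ have second eigenvalue at most $\lambda\ge0$. Put $b=\lambda$ on the cells of size $j$. By \eqref{eq:link} the corresponding forms $Q_\tau$ are positive semidefinite, and cells of size $j$ have surplus $1-j\lambda$.
\end{exa}

\subsection{Technical contributions}

Our first result turns a certificate into an actual local spectral expander.

\begin{thm}[Realization]\label{thm:real}
For all $d\ge2$ and $\eps>0$ there are $\lambda<1/d$ and $C$ as follows. For every $\eps$-certified $d$-complex $Z$ there are a finite pure $d$-dimensional simplicial complex $X$ satisfying Garland's condition with parameter $\lambda$, and a continuous map $X\to|Z|$. Each $d$-face of $X$ is assigned a cell of $Z$ and is mapped into the closure of that cell. The fraction of $d$-faces assigned to a cell $T$ is at most $Cw(T)/w(Z)$.
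\end{thm}

The second is a finite version of Theorem~\ref{thm:cusp}.

\begin{thm}[Capped complex]\label{thm:cap}
For every $d\ge27$ there are $\eps>0$ and a finite $\Delta$-complex $\Sigma\cong S^{d-1}$ with a vertex $p$ as follows. For every $\delta>0$ there is an $\eps$-certified $d$-complex $H$, with subcomplexes $\Sigma\subset H'\subset H$, such that
\begin{enumerate}
\item $w(H)\le1/\eps$, $w(H\setminus H')\le\delta$, and every cell of $\Sigma$ has weight at least $\eps$;
\item some integer $(d-1)$-cocycle on $H'$ takes the value $1$ on the fundamental class of $\Sigma$;
\item $D_p\succeq0$.
\end{enumerate}
\end{thm}

The third uses copies of $H$ to replace the top faces of an expander by pieces that are hollow, apart from cells of negligible weight. Call a finite pure $d$-dimensional simplicial complex $Y$ a \emph{$k$-base} if each vertex is in at most $k$ top faces and, for the balanced weights giving top faces weight $1$, every link of dimension at least one has second eigenvalue at most $1/(4d)$. Kaufman and Oppenheim \cite{KO18} showed that for every $d$ there is a $k$ for which there are arbitrarily large $k$-bases.

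\begin{thm}[Hollowing]\label{thm:glue}
For all $d\ge27$ and $k$ there is $\eps>0$ as follows. Let $Y$ be a $k$-base with $n$ top faces and $(d-1)$-skeleton $K$, and let $\delta>0$. Then there is an $\eps$-certified $d$-complex $Z\supset K$ with $w(Z)\ge n$ that is a union of subcomplexes $P_\sigma$, one for each top face $\sigma$ of $Y$. These are disjoint outside $K$ and satisfy $P_\sigma\cap K=\partial\sigma$ and $w(P_\sigma)\le1/\eps$. Each has a subcomplex $P'_\sigma\supset\partial\sigma$ that retracts onto $\partial\sigma$, with $w(P_\sigma\setminus P'_\sigma)\le\delta$.
\end{thm}

\subsection{Organization of the paper}

Section~\ref{sec:main} deduces Theorem~\ref{thm:main}. Section~\ref{sec:real} proves Theorem~\ref{thm:real}, and Section~\ref{sec:glue} derives Theorem~\ref{thm:glue} from Theorem~\ref{thm:cap}. The heavy-tailed complex is left to Section~\ref{sec:cusp}, where we prove Theorems~\ref{thm:cusp} and~\ref{thm:cap}. The appendix checks that Oppenheim's trickling down theorem applies to countable $\Delta$-complexes.

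\section{Small overlap via hollow faces}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $k$ for which there are arbitrarily large $k$-bases. Take $\eps$ from Theorem~\ref{thm:glue}, and then $\lambda,C$ from Theorem~\ref{thm:real}. These depend only on $d$. Let $Y$ be a $k$-base with $n$ top faces, let $\delta>0$, and let $Z$ be given by Theorem~\ref{thm:glue}.

Let $g:K\to\RR^d$ be affine on faces and generic on vertices. Then any $d+1$ pairwise disjoint ridges span hyperplanes with no common point. Fix $y\in\RR^d$ and consider the top faces $\sigma$ with $y\in g(\partial\sigma)$. A maximal pairwise disjoint family of them has at most $d$ members, so there are at most $d(d+1)k$ of them in all.

Extend $g$ over each $P'_\sigma$ by composing with the retraction, and then over $|Z|$ by Tietze's theorem. The cells whose closures have $y$ in their image have total weight at most $n\delta+d(d+1)k/\eps$. Now compose with the map $X\to|Z|$ of Theorem~\ref{thm:real}. The fraction of $d$-faces of $X$ covering $y$ is at most
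$$C\left(\delta+\frac{d(d+1)k}{\eps n}\right),$$
which is less than $c$ for small $\delta$ and large $n$.
\end{proof}

\section{Simplicial complexes from certificates}\label{sec:real}

We prove Theorem~\ref{thm:real} in two steps. We first thicken $Z$ by allowing positions to be repeated, with factorial weights of the kind used by Golowich \cite{Gol21} for products of a graph with a complete complex (see also \cite{LMY20}). We then sample a simplicial complex by a multi-level version of the random labelling in \cite{GW16}.

\subsection{Thickening}

A \emph{label} of a nonempty finite set $J$ is a pair $(T,\pi)$, where $T$ is a cell of $Z$ and $\pi$ is a surjection from $J$ to the positions of $T$. It restricts to a nonempty subset of $J$ by restricting $\pi$ and deleting the positions no longer hit. Put $b=-1$ on vertices, so that vertices also have surplus at least $\eps$ (we may assume $\eps\le1$). For small $\eta>0$ and $|J|=d+1$, define
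$$W(T,\pi)=\eta^{|T|}w(T)\prod_i\prod_{m=1}^{n_i-1}\big(m-\eta b(T,i)\big),\qquad n_i=|\pi^{-1}(i)|.$$

Fix a label $(\tau,\pi)$ of a set $J$ of size $d-1$. Its \emph{label graph} has as nodes the extensions of the label to one more element. The weight of an ordered pair of nodes is the total $W$-weight of their common extensions to two more elements.

\begin{lem}\label{lem:thick}
If $\eta$ is small enough in terms of $d$ and $\eps$, the random walk on every label graph has second eigenvalue at most $1/d-\eta\eps/(2d^2)$.
\end{lem}

\begin{proof}
Implied constants depend only on $d$ and $\eps$. A new element either repeats a position $i$ of $\tau$, or creates a new position and so determines a state $x$ of $\lk\tau$. Write $s(x)$ for the surplus of the cell of $x$. Let $n_i=|\pi^{-1}(i)|$ and $c_i=n_i-\eta b(\tau,i)$, and define $c_{x,i}$ in the same way with $\tau$ replaced by the cell of $x$. Divide all weights by the expression defining $W$, evaluated at $(\tau,\pi)$. There are numbers $p_x=(1+O(\eta))w(x)/w(\tau)$ for which the weights are as follows.
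\begin{itemize}
\item The pair $(i,j)$ has weight $c_ic_j+c_i1_{i=j}$.
\item The pair $(i,x)$ has weight $\eta p_xc_{x,i}$.
\item Mapping both elements to the same new position contributes $\eta p_x(1-\eta b(x))$ to $(x,x)$.
\item Each edge $e=xy$ of $\lk\tau$ contributes $(1+O(\eta))\eta^2w(e)/w(\tau)$ to $(x,y)$ and to $(y,x)$.
\end{itemize}
Since $\sum_in_i=d-1$, the weighted degrees of $i$ and $x$ are
$$c_i\big(d+\eta s(\tau)+O(\eta^2)\big)\quad\text{and}\quad\eta p_x\big(d+\eta s(x)+O(\eta^2)\big).$$

Take a function with values $u_i$ and $f(x)$. Let $\mathcal A$ be its adjacency form and $\mathcal D$ its degree-weighted sum of squares. Put
$$U=\sum_ic_iu_i,\qquad F=\sum_xp_xf(x),\qquad\mathcal N=\sum_ic_iu_i^2+\eta\sum_xp_xf(x)^2.$$
We have $c_{x,i}=c_i+O(\eta)$ and $\sum_xp_x=O(1)$. By Cauchy--Schwarz,
$$\mathcal A-\frac{\mathcal D}d=U^2+2\eta UF-\frac{\eta^2D_\tau(f)}{w(\tau)}-\frac\eta d\Big(s(\tau)\sum_ic_iu_i^2+\eta\sum_xp_xs(x)f(x)^2\Big)+O(\eta^{3/2})\mathcal N.$$
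On the hyperplane $U=-\eta F$, the first two terms add up to $-\eta^2F^2=-\eta^2M_\tau(f)^2/w(\tau)^2+O(\eta^2)\mathcal N$. Together with the third they give $-\eta^2Q_\tau(f)/w(\tau)\le0$, up to the error term. So on this hyperplane
$$\mathcal A-\mathcal D/d\le-\big(\eta\eps/d-O(\eta^{3/2})\big)\mathcal N.$$
Since $\mathcal D=(d+O(\eta))\mathcal N$, the lemma follows from the Courant--Fischer theorem.
\end{proof}

\subsection{Sampling}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Fix $\eta$ as in Lemma~\ref{lem:thick} and let $N\to\infty$ with $Z$ fixed. Independently give each nonempty $J\subset[N]$ of size at most $d+1$ a random label. The label is uniform if $|J|\le d$, and has probability proportional to $W$ if $|J|=d+1$. Call $J$ \emph{consistent} if its label restricts to the label of each nonempty subset. The consistent sets form a simplicial complex $X$. Map a face labelled $(T,\pi)$ to $T$ by the affine extension of $\pi$. These maps agree on intersections, so they define a continuous map $X\to|Z|$.

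A set of size $d+1$ is consistent with a given label with probability proportional to the $W$-weight of that label. The labels with cell $T$ have total weight within a factor depending on $d,\eta$ of $w(T)$. Chebyshev's inequality now gives the bound on the fraction of faces assigned to $T$, with probability tending to one.

Next let $J$ be consistent of size $d-1$, and condition on the labels of its subsets. Each $y\notin J$ independently makes $J\cup y$ consistent with any given extended label, with a positive probability that is the same for all extensions. Condition further on the labels of the subsets of every $J\cup y$. The edges of the link of $J$ are then independent, and each is present with probability proportional to the corresponding weight in the label graph. By Hoeffding's inequality and its matrix version, outside an event of probability $e^{-N^{\Omega(1)}}$ the following hold: all nodes of the label graph occur equally often up to $o(N)$, all degrees are within $o(N)$ of their means, and the adjacency matrix is within $o(N)$ of its mean in norm. So the link has second eigenvalue at most $1/d-\eta\eps/(2d^2)+o(1)$. A union bound covers all $J$, and we take $\lambda=1/d-\eta\eps/(3d^2)$.

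It remains to check purity and connectivity. Any label extends to a new element by repeating a position. A fresh vertex realizes this extension with constant probability, so with high probability every face of size at most $d$ lies in a larger one. Let $1\le|J|\le d-1$, and let $y,y'$ be in the link of $J$. Extend the labels of $J\cup y$ and $J\cup y'$ to a fresh vertex $z$ by repeating the position of one fixed element of $J$. The two extensions agree on $J\cup z$, so each $z$ is independently a common neighbor of $y$ and $y'$ with constant probability. Thus all these links are connected with high probability. Likewise, two vertices of $X$ whose labels are equal or adjacent in $Z$ have a common neighbor. Since $Z$ is connected, so is $X$.
\end{proof}

\section{Hollowing out an expander}\label{sec:glue}

Here we prove Theorem~\ref{thm:glue}, assuming Theorem~\ref{thm:cap}. The idea is to replace one ridge $\rho$ of each top face $\sigma$ by a parallel copy $\rho'$, and to make $\rho-\rho'$ homologous to the sphere $\Sigma$ in a private copy of $H$. We tie $\rho'$ to $\rho$ in each of the $d$ links that contain them, so that every link of codimension two still looks like a link of $Y$.

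\subsection{The pieces $P_\sigma$}

Order the vertices of $Y$, so that it is a $\Delta$-complex. An \emph{expansion} attaches a simplex along a map of a horn, that is, of all its facets but one. It adds two cells, the \emph{filler} and its \emph{free face}, and does not change the homotopy type. A $\Delta$-complex is \emph{Kan} if every horn in it can be filled. We use two results from topology.

\begin{itemize}
\item (Rourke--Sanderson \cite[\S5]{RS71}.) Let $L\subset F$ be $\Delta$-complexes and let $E$ be Kan. A continuous map $|F|\to|E|$ that is a $\Delta$-map on $L$ is homotopic, relative to $|L|$, to a $\Delta$-map.
\item (Hopf's extension theorem \cite[\S8.1]{Spa66}.) Let $P$ be a CW complex of dimension at most $d$ and $S\cong S^{d-1}$ a subcomplex. If $H^{d-1}(P;\ZZ)\to H^{d-1}(S;\ZZ)$ is onto, then $P$ retracts onto $S$.
\end{itemize}

Fix a top face $\sigma$, and let $\rho=\rho_\sigma$ be its first ridge, with positions $0,\dots,d-1$. Take a copy of $H$ and identify $p$ with the first vertex of $\sigma$. Let $\alpha$ be the cocycle on $H'$. Let $E_0$ be the union of $\Sigma$ and the $(d-2)$-skeleton of $\sigma$. Repeatedly filling all horns gives a Kan complex $E_\infty\supset E_0$, and the restriction of $\alpha$ to $E_0$ extends to an integer cocycle on $E_\infty$.

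Add a new ridge $\rho'$ with the same faces as $\rho$. Put $\alpha(\rho)=1$ and $\alpha(\rho')=0$, and put $\alpha=0$ on the other ridges of $\sigma$. Add a $d$-cell $\sigma'$ whose facets are those of $\sigma$, with $\rho'$ in place of $\rho$. Clearly $\alpha(\partial\sigma')=0$.

\begin{lem}\label{lem:tie}
For each $i\in\{0,\dots,d-1\}$ one can attach a $d$-cell $t_i$ whose $i$th facet is $\rho$, whose $(i+1)$st facet is $\rho'$, and whose other facets lie in $E_\infty$, such that $\alpha(\partial t_i)=0$.
\end{lem}

\begin{proof}
Let $F$ be the union of the facets of the standard $d$-simplex other than the $i$th and $(i+1)$st. Let $L\subset F$ consist of the faces that do not contain both $i$ and $i+1$. The affine map onto $\rho$ that identifies $i$ with $i+1$ sends $F$ into $\partial\rho\subset E_0$, and it is a $\Delta$-map on $L$. Any $\Delta$-map $F\to E_\infty$ agreeing with it on $L$ specifies a cell $t_i$ with the required facets. The integer $\alpha(\partial t_i)$ depends only on the homotopy class of this $\Delta$-map relative to $L$, and by Rourke--Sanderson every class occurs. Adding a multiple of the sphere $\Sigma$ to the map in the interior of one facet changes this integer by any amount we like.
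\end{proof}

We call the $t_i$ \emph{ties}. Their facets other than $\rho,\rho'$ lie in a complex $E$ obtained from $E_0$ by finitely many expansions. Only fillers of dimension at most $d$ are needed, since larger ones add no cells of dimension below $d$. The restriction of $\alpha$ to $\Sigma$ has a fixed cohomology class, so after changing $\alpha$ by a coboundary we may use the same expansions and ties for all $Y$, $\sigma$ and $\delta$. Put
$$P_\sigma=\partial\sigma\cup H\cup E\cup\{\rho',\sigma',t_0,\dots,t_{d-1}\},$$
and define $P'_\sigma$ in the same way with $H'$ in place of $H$. Then $\alpha$ is a cocycle on $P'_\sigma$ with $\alpha(\partial\sigma)=\pm1$. By Hopf's theorem, $P'_\sigma$ retracts onto $\partial\sigma$.

\subsection{Certifying the union}

We build $Z=\bigcup_\sigma P_\sigma$ in boundedly many stages, treating all $\sigma$ at once. Each stage has a small parameter $t\le1$, chosen in terms of $d$, $k$ and the earlier stages. Each cell of $K$ lies in boundedly many $\sigma$, and the cells to which we attach have weights bounded below. So no constant will depend on $Y$ or $\delta$.

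We use the following estimate twice. Suppose that states of total weight $O(t)$ are added to $\lk\tau$, where $1/w(\tau)$ and $\deg\tau$ are bounded. By Cauchy--Schwarz, for any fixed $\theta>0$ the term $M_\tau(f)^2/w(\tau)$ decreases by at most
\begin{equation}\label{eq:light}
\theta\|f_{\rm new}\|^2+O(t)\|f_{\rm old}\|^2.
\end{equation}

Call a complex containing $K$ \emph{almost certified} if it satisfies Definition~\ref{dfn:cert} for some constant, with the following changes. The ridges of $K$ have degree and allocation zero, and $D_\tau\succeq0$ for each $\tau\in K$ of size $d-1$.

\begin{proof}[Proof of Theorem~\ref{thm:glue}]
\emph{The skeleton.} Give $K$ the balanced weights of $Y$, so that $w(K)\ge n$. Put $b=1/(4d)$ on cells of size at most $d-1$, and $b=0$ on ridges. By Example~\ref{exa:balanced}, $K$ is almost certified.

\emph{The copies of $H$.} Multiply their weights by $t$ and attach them, keeping the weights of the vertices of $K$. Only the links of these vertices change. Since $D_p\succeq0$, we can absorb \eqref{eq:light} by raising the allocation of the new states by half their surplus, and that of the old states by $O(t)$. The result is almost certified.

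\emph{One expansion.} Give the filler and the free face weight $t$. Put $b=3/(4d)$ at each position of the free face, unless it is a vertex. If the filler has size at most $d$, put $b=-1$ at its position opposite the free face and $b=1/(4d)$ at its other positions. The free face has degree $1$, so both cells have surplus at least $1/4$ where this is required. The link of the free face has a single state, and its form $Q$ is zero.

The filler creates edges of weight $t$ in old links. If such an edge joins two old states, add $t$ to the product $wb$ at both ends. If it joins the free face to an old state, add $2dt$ to $wb$ at the old state. Each state given by the free face has exactly one edge, and $2uv\le u^2/(2d)+2dv^2$. So each old form $D_\tau$ increases by at least $\|f_{\rm new}\|^2/(4d)$. For $\tau\in K$ of size $d-1$ this preserves $D_\tau\succeq0$, and no ridge of $K$ is touched. In the other affected links, absorb \eqref{eq:light} by raising the old allocations by $O(t)$. Old surpluses fall by $O(t)$, so the result is almost certified. Repeating this step adds all the complexes $E$.

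\emph{The remaining cells.} Give $\rho'$ and $\sigma'$ weight $t$, and give the ties weight $t^{3/4}$. Call the old ridges outside $K$ \emph{auxiliary}. Their weights, where they meet a tie, and their surpluses are bounded below independently of $t$. Start with allocation zero on $\rho'$, and change the products $wb$ in the links of cells of size $d-1$ as follows.
\begin{enumerate}
\item For an edge from a tie that joins $\rho$ to $\rho'$, or joins two auxiliary ridges, add $t^{3/4}$ at both ends.
\item For an edge from a tie that joins an auxiliary ridge to $\rho$ or $\rho'$, add $t^{1/4}$ at the auxiliary end and $t^{5/4}$ at the other.
\item For an edge from $\sigma'$, add $t/(2d)$ at both ends.
\item In the link of each $\tau\in K$, subtract $t\,w(x)/(8d)$ at each state $x$ from $K$, and add $C_1t^{1/2}w(x)$ at each auxiliary state $x$. Here $C_1$ is a large constant.
\end{enumerate}
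After (1) and (2), every edge from a tie contributes a nonnegative form to $D_\tau$. This settles the links of cells outside $K$, which have no new states.

Now let $\tau\in K$ have size $d-1$. Write $f_K$ and $f_{\rm aux}$ for the restrictions of $f$, and put $m=M_\tau(f_K)$. For each $\sigma$ with $\rho_\sigma\supset\tau$, let $g_\sigma=f(\rho'_\sigma)-f(\rho_\sigma)$. Exactly one tie joins these two states in $\lk\tau$, and it contributes $t^{3/4}g_\sigma^2$. If all $g_\sigma$ vanished, the edges from the cells $\sigma'$ would contribute $t$ times $\|f_K\|^2/(2d)$ minus the adjacency form of the link in $Y$. So \eqref{eq:link} gives
$$D_\tau(f)\ge\frac t{8d}\|f_K\|^2-\frac{tm^2}{w(\tau)}+t^{3/4}|g|^2-O(t)\big(|g|\,\|f_K\|+|g|^2\big)+C_1t^{1/2}\|f_{\rm aux}\|^2.$$
Also $M_\tau(f)=m+e$, where $e^2=O(\|f_{\rm aux}\|^2+t^2\|f_K\|^2+t^2|g|^2)$, and $(m+e)^2\ge t^{1/2}(m^2/2-e^2)$. Adding the two bounds shows that $Q_\tau\succeq0$ for $C_1$ large and $t$ small.

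Finally we check the surpluses. Auxiliary ridges lose $O(t^{1/4})$. For $\rho$ and $\rho'$, the $d$ ties add $dt^{3/4}$ to $w\cdot\deg$, and cost $dt^{3/4}+O(t^{5/4})$ in (1) and (2). Each $\sigma'$ adds $t$ to $w\cdot\deg$ for each of its facets, and costs $t/2$ in (3). Hence $\rho'$ has surplus $1/2-O(t^{1/4})$. By (4), each ridge of $K$ has surplus at least $t/8-O(t^{5/4})$. Fixing $t$ small makes $Z$ certified. The bounds on $w(P_\sigma)$ and $w(P_\sigma\setminus P'_\sigma)$ follow from Theorem~\ref{thm:cap}.
\end{proof}

\section{A local spectral expander with heavy tails}\label{sec:cusp}

We now construct $G$. Throughout this section,
$$r=13,\qquad2\gamma=39.9,\qquad\mu=\frac1{2\gamma-3}=\frac{10}{369}.$$
These values satisfy the two inequalities that matter:
\begin{equation}\label{eq:window}
2\gamma-1<3r,\qquad\frac14+\frac{3\mu}4+2r(r-1)\mu^2=0.4994\ldots<\frac12.
\end{equation}
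The first says that our cocycle is not square-summable. The second will control every eigenvalue except the one that the cocycle itself produces.

\subsection{The complex and its cocycle}

A cell of $G$ consists of $r$ tuples of integers, one of each \emph{color} $1,\dots,r$, each taken modulo translation. The tuples have lengths at most $3$, and at most one has length $3$. The list of lengths is the \emph{pattern} of the cell. Faces are obtained by deleting entries. A top cell has one triple and $r-1$ pairs, so $\dim G=2r$.

Let $h,\kappa>0$ be small. For a cell $T$, let $V_j(T)$ be $h^2$ times the sum of the squared deviations of its $j$th tuple from their mean. Put $\Theta(T)=1+\sum_jV_j(T)$, which can only decrease on passing to a face. A top cell whose triple has color $j$ gets weight proportional to
\begin{equation}\label{eq:weight}
\Theta^{-\gamma}\big(1-\kappa V_j/\Theta\big).
\end{equation}
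Top cells have $r+1<2\gamma$ free coordinates, so the total is finite. Extend to balanced weights, normalized by $w(\emptyset)=1$. For $\kappa=0$ this is a discretized multivariate Student distribution.

On a ridge with pattern $(2,\dots,2)$ and pairs $(x_j,y_j)$, put $\alpha=\prod_j(y_j-x_j)$. On other ridges put $\alpha=0$. This is a cocycle, because $(z-y)-(z-x)+(y-x)=0$. The ridge with all pairs equal to $(0,1)$ generates a join of $r$ circles, which is a sphere $\Sigma_0\cong S^{2r-1}$, and $\alpha$ takes the value $1$ on it. So $\alpha$ is nontrivial.

The cells of codimension two have, up to order, the patterns
$$(1,2,\dots,2),\qquad(3,1,1,2,\dots,2),\qquad(3,0,2,\dots,2).$$
The last kind has a link with one state. For the other two we first study the \emph{continuous link}. In it we multiply all coordinates by $h$, let the two added points range over $\RR$, and use \eqref{eq:weight} as a density.

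\subsection{The continuous links}

Adding a point $y$ to a tuple of length $n\ge1$ with mean $\bar x$ increases $\Theta$ by the square of $\sqrt{n/(n+1)}\,(y-\bar x)$. Let $\zeta$ be this quantity divided by $\sqrt{\Theta(\tau)}$. A state of the link of $\tau$ consists of a color, a value of $\zeta$, and the \emph{slot} in the tuple at which the point is inserted.

Let $\nu$ be the probability measure with density proportional to $(1+\zeta^2)^{1/2-\gamma}$. Let $\xi$ have density proportional to $(1+\xi^2)^{-\gamma}$, so that $\EE\xi^2=\mu$. When $\kappa=0$, the variable $\zeta$ has law $\nu$, and it moves by one of the two operators
$$T_0f(\zeta)=\EE f\Big(\sqrt{1+\zeta^2}\,\xi\Big),\qquad T_1f(\zeta)=\EE f\Big(\frac\zeta2+\frac{\sqrt3}2\sqrt{1+\zeta^2}\,\xi\Big).$$
It moves by $T_0$ when the two added points have different colors, and by $T_1$ when both are added to the same singleton. Both operators are self-adjoint on $L^2(\nu)$. We bound their spectra by the standard method of contracting a seminorm (see, e.g., \cite{Oll09}).

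\begin{lem}\label{lem:ops}
$T_0$ annihilates odd functions and has norm at most $\mu$ on $1^\perp$. We have $T_1\zeta=\zeta/2$, and $T_1$ has norm at most $\theta:=1/4+3\mu/4$ on $\{1,\zeta\}^\perp$.
\end{lem}

\begin{proof}
The statements on odd functions and on $\zeta$ hold because $\xi$ is symmetric. Note that $\nu$ has a finite fourth moment. If $f$ is a Lipschitz function of $\zeta^2$, then so is $T_0f$, with Lipschitz constant multiplied by at most $\mu$. So if $f\perp1$, then $\|T_0^nf\|=O(\mu^n)$, and the spectral measure of $f$ is supported in $[-\mu,\mu]$. Such $f$ are dense among even functions of mean zero.

For $T_1$, let $f''$ be bounded, and let $y$ denote the argument of $f$ in the definition. Then
$$(T_1f)''=\EE\Big[f''(y)\Big(\frac12+\frac{\sqrt3\,\xi\zeta}{2\sqrt{1+\zeta^2}}\Big)^2\Big]+\EE\Big[\big(f'(y)-f'(\zeta/2)\big)\frac{\sqrt3\,\xi}{2(1+\zeta^2)^{3/2}}\Big].$$
The two terms are bounded by $\|f''\|_\infty$ times $\frac14+\frac{3\mu\zeta^2}{4(1+\zeta^2)}$ and $\frac{3\mu}{4(1+\zeta^2)}$ respectively. Hence $\|(T_1f)''\|_\infty\le\theta\|f''\|_\infty$. So $T_1^nf$ is within $O(\theta^n)$ of an affine function in $L^2(\nu)$, and we conclude as before.
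\end{proof}

\begin{lem}\label{lem:unperturbed}
Let $\kappa=0$. A continuous link of pattern $(3,1,1,2,\dots,2)$ has second eigenvalue at most $\mu<1/(2r)$. Now take pattern $(1,2,\dots,2)$, with singleton of color $a$. Let $\psi$ equal $\zeta$ on states of color $a$, and zero elsewhere. Then $1$ and $1/(2r)$ are simple eigenvalues, the latter with eigenfunction $\psi$. The rest of the spectrum is at most $1/(2r)$ minus a positive absolute constant.
\end{lem}

\begin{proof}
In the first link the color alternates, the slot is refreshed uniformly, and $\zeta$ moves by $T_0$. So Lemma~\ref{lem:ops} gives the bound.

In the second link, a state of color $a$ moves to each of the $r$ colors with probability $1/r$, and any other state moves to color $a$. The slot is refreshed uniformly when the color changes. On a move from $a$ to $a$ it is kept with probability $2/3$. We split $L^2$ into four invariant subspaces.

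On functions that average to zero over the slot, the spectrum is at most $1/(3r)$. On functions of the color alone, the eigenvalues are $1$, $0$ and $-(r-1)/r$. The function $\psi$ has eigenvalue $1/(2r)$. What remains are the tuples $(f_j)$ of functions of $\zeta$ with all $f_j\perp1$ and $f_a\perp\zeta$. Their Rayleigh quotient is
$$\frac{\frac1r\langle f_a,T_1f_a\rangle+\frac2r\sum_{j\ne a}\langle f_a,T_0f_j\rangle}{\|f_a\|^2+\frac1r\sum_{j\ne a}\|f_j\|^2}.$$
Use Lemma~\ref{lem:ops} and $2\mu\|f_a\|\|f_j\|\le\lambda\|f_j\|^2+\mu^2\|f_a\|^2/\lambda$. The quotient is at most $\lambda$ as soon as $\theta+(r-1)\mu^2/\lambda\le r\lambda$. By \eqref{eq:window}, this holds for some $\lambda<1/(2r)$.
\end{proof}

The eigenvalue $1/(2r)$ comes from $\alpha$, and it sits exactly at Garland's threshold. For a square-summable cocycle, no choice of weights could lower it in all links at once. Here the factor involving $\kappa$ does so.

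\begin{lem}\label{lem:perturbed}
For small enough $\kappa>0$, all continuous links have second eigenvalue at most $1/(2r)-\Omega(\kappa)$.
\end{lem}

\begin{proof}
Edge weights are multiplied by factors in $[1-\kappa,1]$, so each normalized adjacency operator changes by $O(\kappa)$ in norm. By Lemma~\ref{lem:unperturbed}, only the eigenvalue $1/(2r)$ needs attention. It is simple and uniformly isolated. So it becomes the perturbed Rayleigh quotient of $\psi$, up to an error $O(\kappa^2)$.

On a move from color $a$ to color $a$, the mean of the new $\zeta$ is still half the old one, because \eqref{eq:weight} is even in $\xi$. So this Rayleigh quotient equals $\frac12\EE^*q$. Here $q$ is the probability that the next state has color $a$, and $\EE^*$ is the law of a state of color $a$, reweighted by $\zeta^2$.

Such a state is a ridge of pattern $(2,\dots,2)$. Put $u_j=V_j/\Theta$ for this ridge, so that $\sum_ju_j<1$. Let $\omega=\EE(1+\xi^2)^{-1}$. When a point of color $j$ is added, the unperturbed mean of the new value of $V_j/\Theta$ is
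$$\EE\frac{u_j+\xi^2}{1+\xi^2}=\omega u_j+1-\omega.$$
Therefore
$$q=\frac1r\Big(1-\kappa\omega\Big(u_a-\frac1r\sum_ju_j\Big)+O(\kappa^2)\Big)\le\frac1r\Big(1-\kappa\omega\Big(u_a-\frac1r\Big)+O(\kappa^2)\Big).$$
Finally, $u_a=\zeta^2/(1+\zeta^2)$. Under $\zeta^2\,d\nu$, normalized, it has the law $\operatorname{Beta}(3/2,\gamma-2)$. So $\EE^*u_a=3/(2\gamma-1)+O(\kappa)$, and $3/(2\gamma-1)>1/r$ by \eqref{eq:window}.
\end{proof}

\subsection{Back to the lattice}

\begin{proof}[Proof of Theorem~\ref{thm:cusp}]
Fix $\kappa$ as in Lemma~\ref{lem:perturbed}. The logarithm of \eqref{eq:weight} is uniformly Lipschitz in the real coordinates. So rounding the two added points to $h\ZZ$ changes the edge density of a continuous link by a factor $e^{O(h)}$. Dirichlet forms, variances and hence spectral gaps change by such a factor too. The rounded link has the same nonzero spectrum as the link in $G$. Thus for small $h$, all links of codimension two have second eigenvalue at most some $\lambda<1/(2r)$.

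Let $|\tau|\le2r-1$. Some color $a$ has at most one point in $\tau$. Every state of color $a$ is adjacent to every state of another color. If there are no states of other colors, then the pattern is $(3,0,2,\dots,2)$ and there is a single state. So $\lk\tau$ is connected, and Garland's condition holds.

The ridges on which $\alpha\ne0$ have $r$ free coordinates and weight $O(\Theta^{1/2-\gamma})$, and $|\alpha|=O(\Theta^{r/2})$. So $\sum w|\alpha|^p$ converges when $pr+r<2\gamma-1$, that is, when $p<25.9/13=1.992\ldots$
\end{proof}

We record one more property. There is a constant $C_0$ such that every cell $T$ satisfies
\begin{equation}\label{eq:moment}
\sum_{x\in\lk T}\frac{w(x)}{w(T)}\cdot\frac{\Theta(x)}{\Theta(T)}\le C_0.
\end{equation}
Indeed, the left side is at most the mean of $\Theta(\sigma)/\Theta(T)$ over the top cells $\sigma$ extending $T$. For each of the boundedly many ways to choose the colors and slots of the missing points, the Lipschitz property compares this mean with
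$$\int_{\RR^j}(1+|z|^2)^{1-\gamma}dz\Big/\int_{\RR^j}(1+|z|^2)^{-\gamma}dz$$
for some $j\le r+1$. This is finite because $2\gamma-2>r+1$.

\subsection{Capping off the tail}

In this subsection allocations are defined on all nonempty cells, and $w(\emptyset)=1$. Call an allocation \emph{valid} if $Q_\tau\succeq0$ on finitely supported functions for every $\tau$, including the empty cell.

\begin{lem}[Joins]\label{lem:join}
Give a join the product weights, and give each position the allocation it has in its factor. If both allocations are valid, so is the resulting one, and $s(T_1,T_2)=s(T_1)+s(T_2)$.
\end{lem}

\begin{proof}
In the link of $(\tau_1,\tau_2)$, the edges between the two factors contribute $2M_{\tau_1}M_{\tau_2}$ to the adjacency form. This cancels the cross term of $M^2/w$, so $Q=w(\tau_2)Q_{\tau_1}+w(\tau_1)Q_{\tau_2}$. Degrees add, and hence so do surpluses.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cap}]
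\emph{Raising the dimension.} By Lemma~\ref{lem:trickle}, there is $\eps_0\in(0,1/(2r))$ such that links in $G$ of cells of size $j-1$ have second eigenvalue at most $1/j-\eps_0$, for all $j\le2r$. Use Example~\ref{exa:balanced}, with $b=0$ on top cells. This is a valid allocation with surplus zero on top cells and at least $\eps_0$ elsewhere. Let $G^+$ be the join of $G$ with $d-2r-1$ copies of $S^0$, each with unit weights and zero allocation. Then $G^+$ has dimension $d-1$ and the same two properties. Extend $\Theta$ by ignoring the new factors. After increasing $C_0$, \eqref{eq:moment} still holds, and it bounds all degrees by $C_0$.

\emph{An interval.} Put $t=\eps_0/20$ and let $\Lambda$ be large in terms of $d$ and $C_0$. For $0<\chi\le\Lambda$, let $I_\chi$ have cells $\emptyset,p,q,pq$, with weights $1,\Lambda,t,t\chi$. Put $b(p)=-\Lambda/4$ and $b(q)=5t$. Give the edge allocation $-\chi$ in $\lk q$ and $0$ in $\lk p$. Then $Q_q=0$, $Q_p\succeq0$, and
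$$Q_\emptyset=(\Lambda f_p+tf_q)^2-\tfrac14\Lambda^2f_p^2+5t^2f_q^2-2t\chi f_pf_q\ge0.$$
The last inequality follows from $(\Lambda f_p+tf_q)^2\ge\frac12\Lambda^2f_p^2-t^2f_q^2$ and $2t\chi|f_pf_q|\le\frac14\Lambda^2f_p^2+4t^2f_q^2$. The surpluses of $\emptyset,p,q,pq$ are at least $\Lambda$, $\Lambda/4$, $\chi-5t$ and $\chi$ respectively.

\emph{A slowly varying join.} Let $\beta\le1/2$ be small and $L$ large. Put
$$\chi(T)=\Lambda\min\big\{1,(\Theta(T)/\sqrt L)^\beta\big\}.$$
Consider the cells $(T,U)$ with $T\in G^+$ and $U\subset\{p,q\}$. Give each the weight and allocation that it has in the join $G^+*I_{\chi(T)}$. For $x\in\lk T$, let $R_x=\Theta(x)/\Theta(T)$ and $g_x=\chi(x)/\chi(T)$. Then $1\le g_x\le R_x^\beta\le1+2\beta R_x^{1/2}$. By \eqref{eq:moment},
\begin{equation}\label{eq:slow}
\sum_{x\in\lk T}\frac{w(x)}{w(T)}(g_x-1)^2\le4C_0\beta^2.
\end{equation}

Compare the link of $(T,U)$ with its link in $G^+*I_{\chi(T)}$. The allocations agree. Write both forms $Q$ in the coordinates $\sqrt{w}f$, where $w$ is the respective weight of a state.
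\begin{itemize}
\item If $U=\emptyset$, the forms agree.
\item If $U=p$ or $U=q$, the only difference is that the entry joining $x$ to the state $(T,pq)$ is multiplied by $g_x$. This entry is at most $\sqrt{\Lambda w(x)/w(T)}$ in the join.
\item If $U=pq$, the vector defining the rank-one term is multiplied coordinatewise by $\sqrt{g_x}$. The entry of an edge $e=xy$ is multiplied by $\sqrt{gg'}$, where $g=\chi(e)/\chi(x)$ and $g'=\chi(e)/\chi(y)$. We have $0\le\sqrt{gg'}-1\le\frac12(g-1)+\frac12(g'-1)$.
\end{itemize}
Apply Cauchy--Schwarz and \eqref{eq:slow}, at $T$ and at the cells of its states. In each case the two forms differ by $O(\beta)$ in norm, with a constant depending only on $\Lambda$ and $C_0$. So adding $O(\beta)$ to every allocation makes it valid. Degrees are at least what they are in the join, since $g_x\ge1$. Fix $\beta$ small. By Lemma~\ref{lem:join}, every cell of size at most $d$ now satisfies
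$$s(T,U)\ge\eps_0/2+\chi(T)/4,$$
and when $U=p$ we may replace $\chi(T)$ by $\Lambda$ in this bound.

\emph{Truncation.} Let $H$ consist of the cells of size at most $d+1$ with $\Theta(T)\le L$. This is a finite connected subcomplex. Since $g_x\le R_x^{1/2}$, \eqref{eq:moment} shows that a cell $(T,U)$ of size at most $d$ loses degree at most $C_0(\Theta(T)/L)^{1/2}$. Add the lost degree to each of its allocations. A deleted edge between surviving states then changes $Q$ by at least $w(e)(f(x)+f(y))^2\ge0$, so the required forms remain positive semidefinite. The surplus drops by at most $(d+1)C_0(\Theta(T)/L)^{1/2}$. If $\Theta(T)\le\sqrt L$, this tends to zero as $L\to\infty$. Otherwise $\chi(T)=\Lambda$, which pays for the drop. So all surpluses are at least $\eps_0/4$ for large $L$.

\emph{The vertex $p$.} By Cauchy--Schwarz, $M_p(f)^2/w(p)$ is at most $2C_0\|f_1\|^2+2t\|f_2\|^2$, where $f_2$ is the restriction of $f$ to the state $pq$ and $f_1$ is the rest. Add $2t$ and $2C_0$ to the respective allocations in $\lk p$. Then $D_p\succeq0$. The edge $pq$ can afford this because $2t=\eps_0/10$, and the other edges at $p$ can afford it because $\Lambda$ is large. Hence $H$ is certified, with a constant independent of $L$.

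\emph{The cocycle.} Let $H'$ consist of the cells of $H$ with $U\ne pq$, and let $\Sigma$ be the join of $\Sigma_0$, the copies of $S^0$ and $\{p,q\}$. The complex $H'$ lies in an iterated suspension of $G$, and the suspension of $\alpha$ restricts to an integer $(d-1)$-cocycle with value $\pm1$ on $\Sigma$. For large $L$, the cells of $\Sigma$ lie in $H'$ and have weights independent of $L$. The total weight of $H$ is bounded. Finally,
$$w(H\setminus H')\le t\sum_{T\in G^+}w(T)\chi(T),$$
which tends to zero as $L\to\infty$ by dominated convergence.
\end{proof}

\appendix
\section{Trickling down for countable $\Delta$-complexes}

The following is Oppenheim's theorem \cite{Opp18}. We include his argument to show that it applies in our setting.

\begin{lem}\label{lem:trickle}
Consider a countable $m$-dimensional $\Delta$-complex with finite balanced weights, and let $|\tau|\le m-2$. Suppose that $\lk\tau$ is connected, and that the links of all cells of size $|\tau|+1$ have second eigenvalue at most $\lambda\in[0,1/2)$. Then $\lk\tau$ has second eigenvalue at most $\lambda/(1-\lambda)$. In particular, for $j\ge2$, a bound $1/(j+1)-\eps\ge0$ at size $j$ gives the bound $1/j-\eps$ at size $j-1$.
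\end{lem}

\begin{proof}
Let $P$ be the random walk on $\lk\tau$, and let $f$ be square-summable. For a state $x=(\rho,i)$, the states of $\lk\rho$ are the edges at $x$. Let $f_x$ assign to each such edge the value of $f$ at its other end. Because the weights are balanced,
$$\sum_x\|f_x\|^2=\|f\|^2,\qquad M_\rho(f_x)=w(x)(Pf)(x),\qquad\sum_xA_\rho(f_x)=A_\tau(f).$$
Summing \eqref{eq:link} over $x$ gives $P\preceq\lambda+(1-\lambda)P^2$. So each point $z$ of the spectrum satisfies $z=1$ or $z\le\lambda/(1-\lambda)$. By connectivity, the only eigenfunctions for $1$ are the constants.
\end{proof}

\end{document}
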